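\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xhdr}[1]{\medskip\noindent\textbf{#1}}

\title{Truthful Procurement from Arbitrary Covering Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Black-box reductions from truthful mechanism design to approximation algorithms
must lose a polynomial factor in general single-parameter domains. For packing
problems, a logarithmic factor is known to suffice. We show that covering
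problems also escape the polynomial barrier. Our main result turns any
$\alpha$-approximation algorithm for a single-parameter covering problem with
$n$ sellers into a universally truthful, individually rational mechanism with
approximation ratio $(1+o(1))\,\alpha\ln n/\ln\ln n$. The reduction uses no
prior, no linear relaxation and no description of the constraints. It applies
whenever the buyer is free to discard a service that she has bought.

The reduction also applies to online algorithms, and there it is optimal. For
each fixed $\alpha>1$ we give an online covering problem with a deterministic
$\alpha$-competitive algorithm, on which every truthful-in-expectation mechanism
has ratio at least $(1-o(1))(\alpha-1)\ln n/\ln\ln n$, whatever its running
time. The worst-case price of truthfulness in online covering is therefore
$(1+o(1))\ln n/\ln\ln n$. Randomization is essential: deterministic mechanisms
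can lose a factor of $\Omega(\sqrt n)$.
\end{abstract}

\section{Introduction}

Algorithmic mechanism design asks how much harder an optimization problem
becomes when its input is held by selfish agents~\cite{NR01}. The most useful
kind of answer is a \emph{black-box reduction}: a procedure that takes any
approximation algorithm, uses it only by running it, and produces a truthful
mechanism of nearly the same quality.

No such procedure exists in general. Chawla, Immorlica and Lucier~\cite{CIL12}
proved that, even for single-parameter agents, a polynomial-time reduction must
sometimes worsen the approximation ratio by a factor polynomial in the number of
agents. This leaves the question of which classes of problems admit a reduction.
The two basic candidates are \emph{packing} problems, where winners can always
be removed, and \emph{covering} problems, where winners can always be added. For
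packing, a loss logarithmic in the range of the values is
achievable~\cite{BLP09}. For covering, we know of no earlier prior-free
reduction that accepts arbitrary algorithms and has a subpolynomial loss.

We give such a reduction. For online algorithms we also determine the best
possible loss, including its leading constant.

\subsection{Offline procurement}

A buyer needs a feasible set of sellers, such as edges that connect given
terminals, or facilities that can serve given clients. Each seller has a private
cost for providing her service. The goal is to minimize the total cost incurred.
If the buyer can discard services, every superset of a feasible set is feasible.
Thus any procurement problem with free disposal is a covering problem.

An allocation rule can be made truthful exactly when it is monotone: a winner
who lowers her bid must still win~\cite{Myerson,AT01}. In a packing problem one
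can enforce monotonicity by keeping agents of roughly equal value and dropping
all others. In a covering problem this step is unavailable. A dropped seller may
be indispensable, and a good solution may need sellers of every cost scale.

\xhdr{Our contributions.}
We transform any $\alpha$-approximation algorithm, deterministic or randomized,
into a mechanism with ratio $(1+o(1))\,\alpha\ln n/\ln\ln n$. The mechanism is
truthful and individually rational for every outcome of its coins. It makes
polynomially many calls to the algorithm, and it does not need to know $\alpha$.
Its guarantee does not depend on the range of the costs. In particular, a
covering problem has a polynomial-time truthful polylogarithmic approximation if
and only if it has a polynomial-time randomized polylogarithmic approximation
algorithm.

\subsection{Online procurement}

Now suppose that the sellers bid at the start, the buyer's requirements arrive
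over time, and her decisions are irrevocable. Exact optimization is then
impossible even with unlimited computation, so one cannot fall back on the VCG
mechanism. The \emph{price of truthfulness} of a problem is the best competitive
ratio of a truthful mechanism, divided by the best competitive ratio of an
algorithm.

\xhdr{Our contributions.}
Our transformation turns online algorithms into online mechanisms, with the same
loss. We complement it with an unconditional lower bound. For every fixed
$\alpha>1$ there is a two-step covering problem that has an $\alpha$-competitive
algorithm, while every truthful-in-expectation mechanism has ratio at least
$(1-o(1))(\alpha-1)\ln n/\ln\ln n$. Since $\alpha$ can be any large constant,
the worst-case price of truthfulness is $(1+o(1))\ln n/\ln\ln n$. This holds
both for universal truthfulness and for truthfulness in expectation.

The lower bound concerns online problems only. We do not determine the optimal
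loss of offline reductions; see Section~\ref{sec:open}.

\subsection{Other contributions}

\xhdr{Power of randomization.}
On the same two-step problem with $\alpha=2$, every deterministic truthful
mechanism has ratio $\Omega(\sqrt n)$. So randomization improves the ratio
exponentially, even if truthfulness must hold for every outcome of the coins.

\xhdr{Extension to divisible services.}
For deterministic algorithms, the reduction extends to problems in which each
seller supplies an arbitrary nonnegative quantity at a private cost per unit.

\subsection{Map of the paper}

Section~\ref{sec:related} reviews earlier work and Section~\ref{sec:prelims}
sets up the model. Section~\ref{sec:transform} gives the transformation, for
offline and online problems at once. Section~\ref{sec:lower} proves the lower
bounds. Section~\ref{sec:divisible} treats divisible services, and
Section~\ref{sec:open} lists open questions.

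\section{Related work}\label{sec:related}

The polynomial lower bound of~\cite{CIL12} holds even for truthfulness in
expectation. Its feasible family is closed neither under adding service nor
under removing it. Pass and Seth~\cite{PS14} extend the impossibility, assuming
one-way functions, to reductions that are given the feasibility constraint.

Most positive prior-free results concern packing. Babaioff, Lavi and
Pavlov~\cite{BLP09} handle arbitrary algorithms, with a loss logarithmic in the
ratio of the largest value to the smallest. Suksompong~\cite{Suk17} studies
downward-closed domains with few possible values. Lavi and Swamy~\cite{LS11}
lose nothing, but need an algorithm whose guarantee holds against a linear
relaxation. Dughmi and Roughgarden~\cite{DR14} need a fully polynomial
approximation scheme. Huang, Wang and Zhou~\cite{HWZ11} treat feasible families
that are invariant under permuting the agents.

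For covering, the closest work is that of Minooei and Swamy. In~\cite{MS12} they
convert Lagrangian-multiplier-preserving algorithms for metric facility location
into truthful-in-expectation mechanisms, even for multi-parameter sellers.
In~\cite{MS13} they give reductions for minimizing expected payments under a
known, possibly correlated, prior. We consider single-parameter sellers only,
but we make no assumption on the problem or the algorithm, and we have no prior.

With independent priors, Hartline and Lucier~\cite{HL10} obtain Bayesian
incentive compatibility at almost no loss in welfare. Gergatsouli, Lucier and
Tzamos~\cite{GLT19} and Banihashem, Hajiaghayi and Lucier~\cite{BHL26} prove
query lower bounds for stronger incentive requirements in that setting.

Our analysis relies on a sampling technique from payment computation. Archer et
al.~\cite{APTT04} estimate the integral of an agent's allocation over her
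possible bids by evaluating the allocation at one random bid. Babaioff,
Kleinberg and Slivkins~\cite{BKS15} resample all bids independently, so that one
run provides such estimates for all agents. For agents with costs, they resample
upwards and bound the loss by the expected inflation of the bids. These works
assume a monotone algorithm and use the estimate to compute payments. We use an
estimate of this kind to bound the cost of making an algorithm monotone.

Gaps between online algorithms and truthful online mechanisms are known on the
selling side. Babaioff, Blumrosen and Roth~\cite{BBR15} exhibit one for auctions
with online supply; see also~\cite{DSS15,FFLMR22}. As in that line of work, we
require truthfulness for each fixed arrival sequence. Averaging the monotonicity
constraints over a heavy-tailed distribution of types, as we do in
Section~\ref{sec:lower}, is a standard method that goes back to
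Myerson~\cite{Myerson}.

\section{Preliminaries}\label{sec:prelims}

\xhdr{Covering problems.}
There is a set $N=[n]$ of sellers. Seller $i$ has a private cost $c_i\in[1,H]$,
where $H$ is known. For a vector $v$ and a set $S$ we write
$v(S)=\sum_{i\in S}v_i$.

An instance is a sequence of \emph{requests}
$\sigma=(\sigma_1,\dots,\sigma_T)$. A solution consists of \emph{public actions}
$a=(a_1,\dots,a_T)$ and sets of purchased sellers
$S_1\subseteq\dots\subseteq S_T\subseteq N$. Public actions model the buyer's
other decisions, such as assigning clients to facilities. They have a known cost
$g(\sigma,a)\ge0$. The \emph{social cost} of the solution is
\[
 c(S_T)+g(\sigma,a).
\]
The set of feasible solutions depends on $\sigma$ but not on $c$. Our only
structural assumption is \emph{free disposal}: a feasible solution stays
feasible when the sets $S_t$ are enlarged. We assume that an optimal solution
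exists, and denote its social cost by $\OPT(c,\sigma)$. Offline problems are the
case $T=1$. An ordinary set system has $T=1$ and no public actions.

\xhdr{Algorithms.}
An algorithm $\A$ receives a vector $v\in[1,\infty)^n$ of costs and a random
seed. It chooses $a_t$ and $S_t$ after seeing $\sigma_1,\dots,\sigma_t$, and
always produces a feasible solution. The sequence $\sigma$ is fixed in advance.
We say that $\A$ has \emph{ratio} $\alpha\ge1$ if, for all $v$ and $\sigma$, its
expected social cost with respect to $v$ is at most $\alpha\cdot\OPT(v,\sigma)$.
When $\sigma$ and the seed are understood, $\A_t(v)$ denotes the set purchased
by time $t$, and $\A(v)=\A_T(v)$.

\xhdr{Mechanisms.}
A mechanism collects bids in $[1,H]$ before the first request, acts as an
algorithm, and makes payments at the end. A seller's utility is her payment,
minus her cost if she is purchased. The mechanism is \emph{truthful in
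expectation} if, for every $\sigma$ and all bids of the others, bidding her cost
maximizes each seller's expected utility. It is \emph{universally truthful} if
this holds for every outcome of its coins. It is \emph{universally individually
rational} if a truthful seller never has negative utility. The ratio of a
mechanism is measured at truthful bids.

\xhdr{Characterization.}
Fix $\sigma$, and let $x_i(c)$ be the probability that seller $i$ is purchased
when the bids are $c$. We use the following necessary condition.

\begin{lemma}[\cite{Myerson,AT01}]\label{lem:monotone}
If a mechanism is truthful in expectation, then $x_i(c_i,c_{-i})$ is
non-increasing in $c_i$, for all $\sigma$, $i$ and $c_{-i}$.
\end{lemma}

\section{The generic transformation for covering problems}\label{sec:transform}

We first state the result informally.

\begin{theorem}[Informal]
Any algorithm with ratio $\alpha$ for a covering problem, offline or online, can
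be turned into a universally truthful mechanism with ratio
$(1+o(1))\,\alpha\ln n/\ln\ln n$. The mechanism runs polynomially many copies of
the algorithm.
\end{theorem}

Free disposal suggests a direct way to obtain monotonicity: buy seller $i$
whenever the algorithm would buy her at her own bid \emph{or at some higher
bid}. By itself this can be very expensive. The algorithm may add any single
seller who raises her bid, at little harm to its own guarantee. The repaired
rule would then buy everybody.

To prevent this, we run the algorithm on randomly inflated bids. A seller of
cost $c_i$ is presented at a higher level $b$ with probability about $c_i/b$. If
the algorithm buys her at that level, it is charged $b$. In expectation it is
charged about $c_i$, which is exactly what the repair costs. Hence the
algorithm's own guarantee pays for all the repairs.

Inflation also raises the optimum, once for each level used. We control this
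with a coarse grid of levels. If consecutive levels differ by a factor $M$, we
pay $M$ for rounding and $\log_M n$ for inflation. The two losses add rather
than multiply, which allows $M$ to be almost as large as $\log n$.

\subsection{Inflating the bids}

Fix an integer $M\ge2$ and let $K=\lceil\log_M n\rceil$. The \emph{grid} is
\[
 \G=\{1,M,M^2,\dots,M^{\lceil\log_M H\rceil}\}.
\]

\begin{definition}\label{def:inflate}
For a bid $c_i$, let $\hat c_i$ be the smallest grid point that is at least
$c_i$, and let $I_i=\G\cap[\hat c_i,\,M^K\hat c_i]$. Draw $U_i$ uniformly from
$(0,1]$. The \emph{inflated bid} $V_i$ is the largest point of $I_i$ that is at
most $c_i/U_i$. If there is no such point, $V_i=\hat c_i$.
\end{definition}

\begin{lemma}\label{lem:inflate}
The inflated bid satisfies $V_i\ge c_i$, and
\begin{itemize}
\item[(a)] $b\cdot\Pr[V_i=b]\ge(1-1/M)\,c_i$ for every $b\in I_i$;
\item[(b)] $\E[V_i]\le(M+K)\,c_i$.
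\end{itemize}
\end{lemma}

\begin{proof}
Clearly $V_i\ge\hat c_i\ge c_i$. For $b\in I_i$ with $b>\hat c_i$ we have
$\Pr[V_i\ge b]=c_i/b$. For every $b\in I_i$ we have $\Pr[V_i>b]\le c_i/(Mb)$.
Subtracting gives (a) when $b>\hat c_i$. When $b=\hat c_i$, we have
$\Pr[V_i=b]\ge1-1/M$ and $b\ge c_i$, which again gives (a).

For (b), the point $\hat c_i$ contributes at most $\hat c_i\le Mc_i$ to the
expectation. Each of the at most $K$ other points of $I_i$ contributes at most
$b\cdot c_i/b=c_i$.
\end{proof}

\subsection{The transformation}

Given an algorithm $\A$, the mechanism $\M$ works as follows.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Mechanism $\M$.}
\begin{enumerate}
\item Collect the bids $c$. Draw $U_1,\dots,U_n$ and one seed for $\A$, all
independently. Compute the inflated bids $V=(V_1,\dots,V_n)$.
\item For every seller $i$ and every $b\in\G$, start a copy of $\A$ on the cost
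vector $(b,V_{-i})$. All copies use the same seed and receive the same requests.
The copy with cost vector $V$ is the \emph{main run}.
\item At time $t$, define the price
\[
 p_i(t)=\max\{b\in\G:\ i\in\A_t(b,V_{-i})\},
\]
with $p_i(t)=0$ if this set is empty. Take the public action of the main run,
and extend the purchased set to $S_t=\{i: c_i\le p_i(t)\}$.
\item At the end, pay $p_i(T)$ to each purchased seller $i$, and nothing to the
others.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:main}
Let $\A$ be an algorithm with ratio $\alpha$ for a covering problem. Then:
\begin{itemize}
\item[(a)] $\M$ always produces a feasible solution, and it is universally
truthful and universally individually rational;
\item[(b)] $\M$ runs at most $n(2+\log_M H)$ copies of $\A$;
\item[(c)] $\M$ has ratio at most
$\displaystyle 1+\alpha\,(M+K)\,\frac{M+1}{M-1}$.
\end{itemize}
\end{theorem}

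We note three features of the mechanism before proving the theorem.
\begin{itemize}
\item It never tests feasibility. It only adds sellers to a solution of $\A$.
\item Its cost vectors do not depend on the requests, which is why it works
online.
\item For rational bids, $V_i$ can be sampled exactly in expected polynomial
time by generating the bits of $U_i$ as they are needed. So $\M$ is efficient
whenever $\A$ is.
\end{itemize}

\begin{proof}
Part (b) holds because $|\G|\le2+\log_MH$.

For (a), each price $p_i(t)$ is non-decreasing in $t$, so the sets $S_t$ are
nested. If $i\in\A_t(V)$, then $p_i(t)\ge V_i\ge c_i$. Hence
$S_t\supseteq\A_t(V)$, and the solution is feasible by free disposal. The price
$p_i(T)$ is determined by $\sigma$, the seed, $U_{-i}$ and $c_{-i}$. It does not
depend on the bid of seller $i$. She is purchased at this price exactly when her
bid does not exceed it. So for every outcome of the coins, truthful bidding is
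optimal and gives nonnegative utility.

We turn to (c). Fix $c$ and $\sigma$. Let $S^*$ and $g^*$ be the final purchased
set and the public cost of an optimal solution, so that $\OPT=c(S^*)+g^*$. By
Lemma~\ref{lem:inflate}(b),
\[
 \Phi:=\E[V(S^*)]+g^*\le(M+K)\,\OPT .
\]
This solution is feasible for every cost vector, and the seed is independent of
$V$. Writing $g$ for the public cost of the main run, we obtain
\begin{equation}\label{eq:mainrun}
 \E\big[V(\A(V))+g\big]\le\alpha\Phi .
\end{equation}

For $b\in\G$, let $\varphi_i(b)=\Pr[i\in\A(b,V_{-i})]$, where the probability is
over $V_{-i}$ and the seed. Seller $i$ is purchased only if
$i\in\A(b,V_{-i})$ for some grid point $b\ge\hat c_i$. The sellers in $S^*$ cost
at most $\OPT$ in total. Applying a union bound to the others gives
\begin{equation}\label{eq:split}
 \E[c(S_T)]\le\OPT
 +\sum_{i\in N}c_i\sum_{b\in I_i}\varphi_i(b)
 +\sum_{i\notin S^*}c_i\sum_{b\in\G,\ b>M^K\hat c_i}\varphi_i(b).
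\end{equation}

Consider the first sum. Since $V_i$ is independent of $V_{-i}$ and of the seed,
Lemma~\ref{lem:inflate}(a) yields
\[
 \E\big[V_i\cdot\mathbf 1\{i\in\A(V)\}\big]
 =\sum_{b\in I_i}b\,\Pr[V_i=b]\,\varphi_i(b)
 \ge\Big(1-\frac1M\Big)\,c_i\sum_{b\in I_i}\varphi_i(b).
\]
Therefore the first sum is at most $\frac{M}{M-1}\E[V(\A(V))]$.

Now consider the second sum, and let $i\notin S^*$. The cost of the optimal
solution under $(b,V_{-i})$ is $V(S^*)+g^*$, whatever $b$ is. The guarantee of
$\A$ on this input implies $b\,\varphi_i(b)\le\alpha\Phi$. Since $M^K\ge n$,
\[
 c_i\sum_{b>M^K\hat c_i}\varphi_i(b)
 \le\alpha\Phi\sum_{k>K}M^{-k}
 \le\frac{\alpha\Phi}{n(M-1)} .
\]
So the second sum is at most $\alpha\Phi/(M-1)$.

Adding $\E[g]$ to \eqref{eq:split} and using \eqref{eq:mainrun}, the expected
social cost of $\M$ is at most
\[
 \OPT+\frac{M}{M-1}\,\alpha\Phi+\frac{\alpha\Phi}{M-1}
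 \le\Big(1+\alpha(M+K)\frac{M+1}{M-1}\Big)\OPT .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:main}
Every algorithm with ratio $\alpha$ for a covering problem yields a universally
truthful mechanism with ratio $(1+o(1))\,\alpha\ln n/\ln\ln n$. The $o(1)$ term
depends only on $n$.
\end{corollary}

\begin{proof}
For large $n$, take $M=\lceil\ln n/(\ln\ln n)^2\rceil$. Then $M\to\infty$,
$K=(1+o(1))\ln n/\ln\ln n$, and $M=o(K)$.
\end{proof}

\section{Lower bounds for online procurement}\label{sec:lower}

In this section $H\ge n$, and mechanisms may use unlimited computation.

\subsection{The weighing problem}

The buyer must assign weights to the sellers before she learns what she needs.
She may then be forced to buy any set that is light by her own weights.

\begin{definition}
Fix $\alpha>1$. The \emph{weighing problem} $\mathcal W_\alpha$ has two steps
and no public costs. The first request is empty, and the buyer answers it by
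announcing a vector $\theta\in[0,\infty)^n$ as her public action. The second
request is a pair $(R,X)$. Here $R\subseteq N$ is nonempty, and $X$ maps vectors
to sets of sellers so that
\begin{equation}\label{eq:legal}
 R\subseteq X(\theta')\quad\text{and}\quad
 \theta'(X(\theta'))\le\alpha\,\theta'(R)
 \qquad\text{for all }\theta'\in[0,\infty)^n .
\end{equation}
A solution is feasible if $S_2\supseteq X(\theta)$.
\end{definition}

\begin{lemma}\label{lem:weighing}
In $\mathcal W_\alpha$ we have $\OPT=c(R)$, and there is a deterministic
algorithm with ratio $\alpha$.
\end{lemma}

\begin{proof}
Every feasible solution buys $R$. If $\theta$ is the indicator vector of
$N\setminus R$, then \eqref{eq:legal} forces $X(\theta)=R$. Hence $\OPT=c(R)$.
The algorithm announces $\theta=c$ and buys $X(c)$, at cost at most
$\alpha\,c(R)$.
\end{proof}

\subsection{Truthfulness in expectation}

\begin{theorem}\label{thm:lower}
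Fix $\alpha>1$. Every truthful-in-expectation mechanism for $\mathcal W_\alpha$
has ratio at least $(1-o(1))(\alpha-1)\ln n/\ln\ln n$ as $n\to\infty$.
\end{theorem}

In the hard distribution, most sellers have cost $1$ and a few have one of $L$
larger costs. We use two kinds of requests. An \emph{audit} forces the purchase
of expensive sellers whose weights are far too low. It makes the mechanism
announce roughly correct weights. A \emph{collection} forces the purchase of
sellers whose weights lie in one of $L$ bands. An average band holds only a
$1/L$ share of the weight, so a large part of it can be collected legally. By
monotonicity, the mechanism must then buy the cheap sellers just as often.

To build the collections we use systematic sampling~\cite{Madow} on items sorted
by weight, as in the rounding argument of Shmoys and Tardos~\cite{ST93}. We
include the short proof.

\begin{lemma}\label{lem:round}
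Consider finitely many items with weights $h_j\in[0,h]$ and numbers
$f_j\in[0,1]$. There are sets $J(u)$, for $u\in[0,1)$, such that
$\Pr[j\in J(u)]=f_j$ when $u$ is uniform, and
$\sum_{j\in J(u)}h_j\le h+\sum_jf_jh_j$ for every $u$.
\end{lemma}

\begin{proof}
Sort the items by decreasing weight. Starting from $0$, give them consecutive
half-open intervals of lengths $f_j$. Let $J(u)$ consist of the items whose
interval contains one of $u,u+1,u+2,\dots$. Item $j$ is chosen with probability
$f_j$. Let $\psi(y)$ be the weight of the item whose interval contains $y$, and
$0$ if there is none. Since $\psi$ is non-increasing, the weight of $J(u)$ is at
most $\psi(u)+\int_u^\infty\psi(y)\,dy\le h+\sum_jf_jh_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $\gamma=\alpha-1$. For a large integer $L$, set $\eps=1/\ln L$ and
\[
 w=\Big\lceil\frac{\gamma L}{\eps^2}\Big\rceil,\quad
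 m=\Big\lceil\frac w\eps\Big\rceil,\quad
 d=\frac1{\eps^2},\quad
 D=\Big\lceil\frac{2w}{\eps\gamma}\Big\rceil,\quad
 s=\Big\lceil\frac{L^2D^L}{\eps^4}\Big\rceil,\quad
 \lambda=\frac{\eps s}{L}.
\]
Both $m$ and $D$ are $\Theta(L\ln^3L)$, so $\ln(ms)=(1+o(1))L\ln L$. Take the
largest $L$ with $ms\le n$. Then $L=(1+o(1))\ln n/\ln\ln n$ and $D^L\le n\le H$.
We assume that $n$ is large enough that $\eps<1/8$ and
\[
 \gamma':=\gamma-\frac1{\eps L}>0 .
\]
Let $\rho$ be the ratio of a truthful-in-expectation mechanism. We may assume
$\rho\le\gamma L$, since otherwise there is nothing to prove.

\xhdr{The costs.}
Form $m$ disjoint \emph{blocks} of $s$ sellers each. Any remaining sellers have
cost $1$ and play no role. Independently for each seller in a block, let
\[
 \Pr[c_i=D^k]=\frac{\eps}{LD^k}\qquad(k=1,\dots,L),
\]
and let $c_i=1$ otherwise. Then $\Pr[c_i=1]\ge1-\eps$. For every block $R$,
\begin{equation}\label{eq:optbound}
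 \E[c(R)]\le(1+\eps)s .
\end{equation}

A block is \emph{regular} if, for every $k\in[L]$, its sellers of cost $D^k$
have total cost between $(1-\eps)\lambda$ and $(1+\eps)\lambda$. The number of
these sellers is binomial with mean $\lambda/D^k\ge L/\eps^3$. By Chebyshev's
inequality and a union bound over $k$, each block is regular with probability at
least $1-\eps$.

\xhdr{The weights.}
The following notions are defined for every vector $\theta$. Order the blocks by
increasing $\theta(Q)$, breaking ties by index. The \emph{targets} of a block
$R$ are the $w$ blocks just before it, or all earlier blocks if there are fewer
than $w$. Every target $Q$ of $R$ has $\theta(Q)\le\theta(R)$. A block is
\emph{exposed} if it is not among the last $w$. An exposed block is a target of
exactly $w$ blocks.

For $i$ in a block $Q$, let $\omega_i=s\,\theta_i/\theta(Q)$, with $\omega_i=0$
if $\theta(Q)=0$. Thus $\omega(Q)\le s$. For $k\in[L]$, define the $k$-th
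\emph{band} of $Q$ and its share by
\[
 B_{Q,k}=\{i\in Q:\ dD^{k-1}<\omega_i\le dD^k\},\qquad
 \beta_{Q,k}=\omega(B_{Q,k})/s .
\]
The bands are disjoint, so $\sum_k\beta_{Q,k}\le1$. Also
$\theta(B_{Q,k})=\beta_{Q,k}\,\theta(Q)$. A band is \emph{crowded} if
$\beta_{Q,k}>1/(\eps L)$. A block has at most $\eps L$ crowded bands.

A seller of cost $D^k$, with $k\ge1$, is \emph{underweighted} if
$\omega_i\le dD^{k-1}$, and \emph{overweighted} if $\omega_i>dD^k$. Otherwise
she lies in $B_{Q,k}$.

From now on, expectations are over $c$ and the vector $\theta$ announced by the
mechanism. The announcement precedes the second request, so the joint
distribution of $(c,\theta)$ is the same for all the requests used below. Call a
block \emph{useful} if it is regular and exposed. Since $w\le\eps m$, the
expected number of useful blocks is at least $(1-2\eps)m$. Let $z_Q$ be the
total cost of the underweighted sellers in $Q$.

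\begin{claim}[Audits]\label{cl:audit}
$\E\big[\sum_{Q\text{ useful}}z_Q\big]\le2\eps\,mL\lambda$.
\end{claim}

\begin{proof}
Fix $c$ and a block $R$. Let $X(\theta)$ consist of $R$ and all underweighted
sellers in the regular targets of $R$. An underweighted seller has
$\omega_i\le c_i\,d/D$. So the underweighted sellers of a regular target $Q$
have total $\theta$-weight at most
\[
 \frac{\theta(Q)}s\cdot\frac dD\cdot(1+\eps)L\lambda
 \le\frac{2\,\theta(R)}{\eps D}.
\]
There are at most $w$ targets and $2w/(\eps D)\le\gamma$. Hence $(R,X)$
satisfies \eqref{eq:legal}.

On bids $c$ and this request, the mechanism buys $X(\theta)$, and its expected
cost is at most $\rho\,c(R)$. Now average over $c$ and a uniformly random block
$R$. An exposed block is a target with probability $w/m$. By
\eqref{eq:optbound},
\[
 \frac wm\,\E\Big[\sum_{Q\text{ useful}}z_Q\Big]\le\rho(1+\eps)s\le2\gamma Ls .
\]
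The claim follows from $w\ge\gamma L/\eps^2$ and $L\lambda=\eps s$.
\end{proof}

If $Q$ is useful and $B_{Q,k}$ is not crowded, let $y_{Q,k}$ be the total cost
of the sellers in $B_{Q,k}$ whose cost is $D^k$. Otherwise let $y_{Q,k}=0$. In
both cases $y_{Q,k}\le(1+\eps)\lambda$.

\begin{claim}\label{cl:mass}
$\E\big[\sum_{Q,k}y_{Q,k}\big]\ge(1-8\eps)\,mL\lambda$.
\end{claim}

\begin{proof}
Let $Q$ be useful. Its sellers of cost greater than $1$ have total cost at least
$(1-\eps)L\lambda$. The underweighted ones account for $z_Q$ of this. An
overweighted seller has $c_i<\omega_i/d$, so these sellers account for at most
$s/d=\eps L\lambda$. The indices $k$ of crowded bands account for at most
$\eps L\cdot(1+\eps)\lambda\le2\eps L\lambda$. Therefore
\[
 \sum_ky_{Q,k}\ge(1-4\eps)L\lambda-z_Q .
\]
Sum over the useful blocks and apply Claim~\ref{cl:audit}. The expectation is at
least $\big((1-2\eps)(1-4\eps)-2\eps\big)mL\lambda\ge(1-8\eps)mL\lambda$.
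\end{proof}

\xhdr{Collections.}
For a block $R$, an index $k\in[L]$ and $u\in[0,1)$, we define a request
$(R,X_{R,k,u})$. Given $\theta$, consider the bands $B_{Q,k}$ that belong to
targets $Q$ of $R$ and are not crowded. Apply Lemma~\ref{lem:round} to these
bands, with weights $\theta(B_{Q,k})\le\theta(R)/(\eps L)$ and numbers
\[
 f_{Q,k}=\frac{\gamma'}{w\,(\beta_{Q,k}+\eps/L)} .
\]
These satisfy $f_{Q,k}\le\gamma L/(w\eps)\le\eps$. Let $X_{R,k,u}(\theta)$
consist of $R$ and the bands in $J(u)$.

Each band has $f_{Q,k}\,\theta(B_{Q,k})\le\gamma'\theta(R)/w$. So the bands in
$J(u)$ weigh at most $\big(\gamma'+1/(\eps L)\big)\theta(R)=\gamma\,\theta(R)$,
and \eqref{eq:legal} holds. Unlike an audit, this request does not depend on
$c$.

Let $Y_k$ be the expected total cost of the purchased sellers of cost $D^k$
under this request, with $R$ and $u$ uniform and independent of everything else.
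We bound $Y=\sum_kY_k$ from both sides.

Given $(c,\theta)$, an uncrowded band $B_{Q,k}$ of an exposed block is collected
with probability $(w/m)f_{Q,k}$. By the Cauchy--Schwarz inequality,
\[
 Y\ge\frac{\gamma'}m\,
 \E\Big[\sum_{Q,k}\frac{y_{Q,k}}{\beta_{Q,k}+\eps/L}\Big]
 \ge\frac{\gamma'}m\cdot
 \frac{\big(\E\sum_{Q,k}y_{Q,k}\big)^2}
      {\E\sum_{Q,k}y_{Q,k}\,(\beta_{Q,k}+\eps/L)} .
\]
The denominator is at most $(1+\eps)^2m\lambda$. Claim~\ref{cl:mass} and the
identity $L\lambda=\eps s$ now give
\begin{equation}\label{eq:Ylow}
 Y\ge\gamma'L\,\eps s\,\frac{(1-8\eps)^2}{(1+\eps)^2}.
\end{equation}

For the other direction, fix $R$, $k$ and $u$. Let $x_i(c)$ be the purchase
probabilities under this fixed request. By independence of the costs and
Lemma~\ref{lem:monotone}, every seller $i$ in a block satisfies
\[
 \E\big[c_i\,x_i(c)\,\mathbf 1\{c_i=D^k\}\big]
 =\frac\eps L\,\E\big[x_i(D^k,c_{-i})\big]
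 \le\frac\eps L\,\E\big[x_i(1,c_{-i})\big]
 \le\frac{\eps}{L(1-\eps)}\,\E\big[c_i\,x_i(c)\big].
\]
By \eqref{eq:optbound}, $\sum_i\E[c_ix_i(c)]\le\rho(1+\eps)s$. Sum over $i$,
average over $R$ and $u$, and sum over $k$. This gives
\begin{equation}\label{eq:Yup}
 Y\le\rho\,\eps s\,\frac{1+\eps}{1-\eps}.
\end{equation}
Comparing \eqref{eq:Ylow} with \eqref{eq:Yup}, we conclude that
$\rho\ge(1-O(\eps))\,\gamma'L=(1-o(1))(\alpha-1)\ln n/\ln\ln n$.
\end{proof}

\begin{corollary}\label{cor:tight}
The supremum of the price of truthfulness over online covering problems with $n$
sellers is $(1+o(1))\ln n/\ln\ln n$. This holds both for universal truthfulness
and for truthfulness in expectation.
\end{corollary}

\begin{proof}
The upper bound is Corollary~\ref{cor:main}. By Lemma~\ref{lem:weighing} and
Theorem~\ref{thm:lower}, the price for $\mathcal W_\alpha$ is at least
$(1-1/\alpha-o(1))\ln n/\ln\ln n$. This holds for every fixed $\alpha>1$.
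\end{proof}

\subsection{The power of randomization}

By Corollary~\ref{cor:main}, $\mathcal W_2$ has a universally truthful mechanism
with ratio $O(\log n/\log\log n)$. Deterministic mechanisms do much worse.

\begin{theorem}\label{thm:det}
For $n\ge3$, every deterministic truthful mechanism for $\mathcal W_2$ has ratio
at least $\sqrt{(n-1)/2}$.
\end{theorem}

\begin{proof}
Let $b=\sqrt{(n-1)/2}$. For distinct $i$ and $j$, let $c^{ij}=c^{ji}$ be the
profile in which $i$ and $j$ have cost $b$ and everyone else has cost $1$. Let
$\theta^{ij}$ be the vector announced on this profile. In each pair, one member
weighs no more than the other. So there is a seller $j$ for which
\[
 P=\{i\ne j:\ \theta^{ij}_i\le\theta^{ij}_j\}
\]
has at least $(n-1)/2=b^2$ elements.

Suppose first that $\theta^{ij}=\theta^{i'j}=:\theta$ for distinct $i,i'\in P$,
named so that $\theta_i\le\theta_{i'}$. Take $R=\{i'\}$ and
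$X(\theta)=\{i,i'\}$, and let $X$ equal $R$ on all other vectors. This request
satisfies \eqref{eq:legal}. On the profile $c^{ij}$ the optimum is $1$, while
the mechanism buys seller $i$ at cost $b$.

Otherwise, the vectors $\theta^{ij}$ with $i\in P$ are all distinct. Take
$R=\{j\}$ and $X(\theta^{ij})=\{i,j\}$ for each $i\in P$, and let $X$ equal $R$
elsewhere. This request also satisfies \eqref{eq:legal}. Under it, each $i\in P$
is purchased on the profile $c^{ij}$. By Lemma~\ref{lem:monotone}, she is still
purchased when she lowers her bid to $1$. So on the profile where $j$ has cost
$b$ and everyone else has cost $1$, the mechanism buys all of $P$. Its cost is
at least $b^2$, and the optimum is $b$.
\end{proof}

\section{Extension to divisible services}\label{sec:divisible}

Suppose that seller $i$ can supply any quantity $q_i\ge0$, at cost $c_iq_i$. The
sets $S_t$ become vectors of quantities that are non-decreasing in $t$. Free
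disposal means that quantities can be increased without losing feasibility. Let
$q_i(v)$ be the final quantity that $\A$ buys from $i$ on the cost vector $v$.

We use the same inflated bids and the same copies of $\A$ as in
Section~\ref{sec:transform}. At each time, the mechanism takes the public action
of the main run. It buys from $i$ the largest quantity bought so far by a copy
$(b,V_{-i})$ with $b\ge c_i$. The final quantity is therefore
\[
 \bar q_i(c_i)=\max\{q_i(b,V_{-i}):\ b\in\G,\ b\ge c_i\}.
\]
Seller $i$ is paid $c_i\,\bar q_i(c_i)+\int_{c_i}^H\bar q_i(\tau)\,d\tau$.

\begin{theorem}
If $\A$ is deterministic and has ratio $\alpha$, then this mechanism is
feasible, universally truthful and universally individually rational. Its ratio
is at most $\alpha+\alpha(M+K)\frac{M+1}{M-1}$, which is
$(1+o(1))\,\alpha\ln n/\ln\ln n$ for $M$ as in Corollary~\ref{cor:main}.
\end{theorem}

\begin{proof}
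At all times the mechanism has bought at least as much as the main run, so it is
feasible. Fix the coins and the other bids. The function $\bar q_i$ is
non-increasing and does not depend on the bid of $i$. A seller of cost $c_i$ who
bids $c_i'$ loses
\[
 \int_{c_i}^{c_i'}\big(\bar q_i(\tau)-\bar q_i(c_i')\big)\,d\tau\ge0
\]
compared with bidding $c_i$. Her truthful utility is
$\int_{c_i}^H\bar q_i(\tau)\,d\tau\ge0$.

Let $q^*$ and $g^*$ be the final quantities and the public cost of an optimal
solution. Put $\Psi=\sum_jV_jq_j^*+g^*$ and $\Phi=\E[\Psi]$. As before,
$\Phi\le(M+K)\OPT$. Lemma~\ref{lem:inflate}(a) gives
\[
 \E\Big[c_i\max_{b\in I_i}q_i(b,V_{-i})\Big]
 \le c_i\sum_{b\in I_i}\E[q_i(b,V_{-i})]
 \le\frac M{M-1}\,\E[V_i\,q_i(V)].
\]
Summed over $i$ and added to the expected public cost, these terms are at most
$\frac M{M-1}\alpha\Phi$.

Now let $b\in\G$ with $b>M^K\hat c_i$, so that $b\ge Mn\,c_i$. Since $\A$ is
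deterministic, $b\,q_i(b,V_{-i})\le\alpha(\Psi+b\,q_i^*)$ for every $V$. Hence
\[
 c_i\,q_i(b,V_{-i})\le\alpha\,c_iq_i^*+\frac{\alpha\Psi}{Mn}.
\]
The right side does not depend on $b$, so it also bounds the maximum over these
levels. Its sum over $i$ has expectation at most $\alpha\,\OPT+\alpha\Phi/M$.
Adding the two bounds proves the theorem.
\end{proof}

\section{Open Questions}\label{sec:open}

\xhdr{The offline loss.}
Can offline covering algorithms be made truthful at a constant loss?
Theorem~\ref{thm:lower} does not rule this out. It relies on the buyer
committing to her weights before she sees the request, whereas an offline
reduction can adapt its queries to the algorithm's earlier answers.

\xhdr{Deterministic mechanisms.}
Is there a deterministic offline reduction for covering with subpolynomial loss?
In the online setting, what is the exact exponent of the loss?
Theorem~\ref{thm:det} shows that it is at least $1/2$.

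\xhdr{Nearly optimal algorithms.}
Our online bounds have coefficients $\alpha$ and $\alpha-1$. They agree
asymptotically for large $\alpha$, but are far apart when $\alpha$ is close to
$1$. What is the right dependence in that range?

\xhdr{Payments.}
We have bounded the social cost, not the buyer's expenditure. Is there a
black-box reduction whose payments are also comparable to those of the VCG
mechanism?

\end{document}
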